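\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\overline{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[PSC and singular sets of codimension $3-2/n$]{Positive scalar curvature and singular sets of codimension $3-2/n$}
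\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Geroch type theorem for incomplete metrics on $X\#W$, where $X$ is any manifold of dimension $n\ge3$ and $W$ is a torus or, more generally, a rationally essential closed manifold. It suffices that the completion be locally compact and that the $r$-neighborhood of its singular set have volume $o(r^{3-2/n})$. The statement is false with $O(r^{3-2/n})$. If the completion is compact, nonnegative scalar curvature forces it to be a smooth flat manifold. We also prove Schoen's conjecture on uniformly Euclidean metrics for all rationally essential manifolds, and for all closed singular sets of zero $(n-3+2/n)$-dimensional Hausdorff measure. No spin assumption is made. Both results are obtained by reduction to the known case of closed smooth manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

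The Geroch conjecture says that the torus $T^n$ carries no metric of positive scalar curvature. It was settled by Schoen--Yau \cite{SY79} for $n\le7$ and by Gromov--Lawson \cite{GL80} for all $n$. The obstruction extends to all closed enlargeable manifolds, spin or not \cite{SY22,CS,BZ}. A larger class consists of the \emph{rationally essential} manifolds: the closed connected oriented $W$ whose fundamental class has nonzero image in $H_n(B\pi_1(W);\Q)$. It contains the oriented aspherical manifolds, and it strictly contains the enlargeable ones \cite{BH}. A recent preprint of OpenAI \cite[Theorem 1.1]{OAI} proves:
\begin{equation}\label{eqn-closed}
\text{\emph{A rationally essential manifold admits no smooth metric with $\Sc>0$.}}
\end{equation}
In another direction, Chodosh--Li \cite{CL} ($n\le7$) and Wang--Zhang \cite{WZ} ($X$ spin) excluded complete metrics of positive scalar curvature on $X\#T^n$ with $X$ noncompact. Chen--Chu--Zhu \cite{CCZ} treated aspherical summands for $n\le5$.

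For incomplete metrics, Dai--Sun--Wang \cite{DSW} proved non-existence and rigidity on $X\#T^n$ when there are finitely many isolated conical singularities and either $n\le7$ or $X$ is spin. We show that the shape of the singularities plays no role. For a connected Riemannian manifold $(M,g)$, let $\M$ be its metric completion, and call $S=\M\setminus M$ the \emph{singular set}. Our hypothesis is that $S$ is \emph{$(3-\frac2n)$-negligible}. This is a covering condition (Definition \ref{defn-negligible}), which holds in particular if
\begin{equation}\label{eqn-volume}
\liminf_{r\to0}\frac{\vol\{x\in M: d(x,S)<r\}}{r^{3-2/n}}=0 .
\end{equation}

\begin{thm}\label{thm-main}
Let $W$ be a rationally essential manifold of dimension $n\ge3$, for instance $T^n$, and let $X$ be any connected $n$-manifold without boundary. Let $g$ be a smooth metric on $M=X\#W$ whose completion is locally compact and whose singular set is $(3-\frac2n)$-negligible. If $\Sc_g\ge0$, then $g$ is Ricci flat; in particular, $\Sc_g$ is nowhere positive. If in addition $\M$ is compact, then $\M$ is isometric to a closed flat manifold, so that $g$ extends smoothly across $S$.
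\end{thm}

We refer to the two conclusions as the non-existence result and the rigidity result.

\begin{rmrk}
The theorem is sharp. For each $n\ge3$ there is a metric with $\Sc>0$ on $\R^n\#T^n$ whose completion is a torus with one singular point, and for which the quotient in \eqref{eqn-volume} is bounded. See Example \ref{exam-sharp}.
\end{rmrk}

The $r$-ball about the tip of $dr^2+r^{2b}g^N$ has volume $O(r^{1+b(n-1)})$. Hence we obtain the following corollary. Its case $b=1$, $W=T^n$ contains Theorems 1.1 and 1.5 of \cite{DSW}.

\begin{cor}
Let $X$ be the interior of a compact manifold with boundary, and let $W$ be rationally essential. Let $g$ be a metric on $X\#W$ which, near each boundary component $N$, is uniformly equivalent to $dr^2+r^{2b}g^N$ on $(0,1)\times N$ for some $b>2/n$. If $\Sc_g\ge0$, then the completion is a closed flat manifold.
\end{cor}

The exponent $3-\frac2n$ comes from work on weighted conformal blow-up; see Bi--Zhu \cite{BZ} and the related papers \cite{BW,WWX,KWW}. The closest earlier result is \cite[Theorem D]{BZ}. It concerns compact enlargeable spaces which are Ahlfors regular and satisfy a Poincar\'e inequality. It gives non-existence when $S$ has Assouad codimension greater than $3-\frac2n$, and rigidity when that codimension is greater than $3-\frac1{n-1}$. Theorem \ref{thm-main} needs neither Ahlfors regularity nor a Poincar\'e inequality, reaches the endpoint, and gives rigidity at the same threshold as non-existence.

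Instead of sending $S$ to infinity, we cut it off and double what remains. The non-existence result follows from \eqref{eqn-closed} and the next theorem, which has no topological hypothesis.

\begin{thm}\label{thm-double}
Let $(M^n,g)$, $n\ge3$, be connected, with locally compact completion and $(3-\frac2n)$-negligible singular set. Suppose that $\Sc_g\ge0$ and that $g$ is not Ricci flat. Then every compact subset of $M$ lies in the interior of a compact smooth domain whose double admits a metric with $\Sc>0$.
\end{thm}

We cut along one of Gromov's $\mu$-bubbles \cite{Gro23}, with a prescribing function of the kind used in the shielding theorem of Lesourd--Unger--Yau \cite{LUY}. For complete metrics, S.~Chen \cite{Chen} has already passed to compact domains and their doubles in this way, and so reproved the theorem of \cite{CCZ}. Here the estimate that makes the double positive is a trace inequality, which comes from minimality and does not involve the second variation. Singular points of the bubble are removed by first making the bubble mean convex near them.

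For rigidity we follow \cite{DSW,DWWW} in showing that $\M$ is an RCD space and then applying a theorem of Mondino--Wei \cite{MW}. Criteria for the RCD condition on almost smooth spaces have been given by Honda \cite{Honda} and Antonelli--Sz\'ekelyhidi \cite{AS}. As in \cite{Honda}, the issue is a gradient bound. We obtain it from an auxiliary quasilinear equation, in any codimension greater than $2$ and without a Sobolev or Poincar\'e inequality (Proposition \ref{prop-RCD}).

In Theorem \ref{thm-main} the singular set stays away from the summand which carries the topology. The following conjecture makes no such restriction. A measurable metric is \emph{uniformly Euclidean} if it is uniformly equivalent to a smooth one.

\begin{conj}[Schoen; see {\cite[Conjecture 1.5]{LM}}]\label{conj-Schoen}
Let $W$ be a closed manifold with nonpositive Yamabe invariant. A uniformly Euclidean metric on $W$ which is smooth, with $\Sc\ge0$, off a closed submanifold of codimension at least three extends to a smooth Ricci flat metric.
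\end{conj}

One has to allow a change of smooth structure along the singular set. Li--Mantoulidis \cite{LM} proved the conjecture for $n=3$, and Kazaras \cite{Kaz} obtained results for $n=4$. Cecchini--Frenck--Zeidler \cite{CFZ} found simply connected counterexamples, so some topological hypothesis is necessary. Wang--Wang--Xie \cite{WWX} proved the conjecture for tori, and proved Ricci flatness for spin enlargeable manifolds. For singular sets in $T^n$ which are not simplicial, they assume that some neighborhood of the set does not carry all of $\pi_1(T^n)$. Bi--Zhu \cite{BZ} ask whether Assouad dimension can be replaced by Hausdorff dimension in their theorem. We prove this for rationally essential spaces; the terms are explained in Section \ref{sect-PI}.

\begin{thm}\label{thm-PI}
Let $(M^n,g)$, $n\ge3$, be connected and oriented. Suppose that $\M$ is compact, is Ahlfors $n$-regular and satisfies a Poincar\'e inequality, and that $\mathcal H^{n-3+2/n}(S)=0$. If $\M$ is rationally essential and $\Sc_g\ge0$, then $\M$ is isometric to a closed flat manifold.
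\end{thm}

\begin{cor}\label{cor-Schoen}
Let $W^n$, $n\ge3$, be rationally essential, and let $S\subset W$ be closed with $\mathcal H^{n-3+2/n}(S)=0$. Let $g$ be a uniformly Euclidean metric on $W$ which is smooth, with $\Sc_g\ge0$, on $W\setminus S$. Then $g$ extends to a smooth flat metric, for a smooth structure on $W$ which agrees with the given one off $S$. In particular, Conjecture \ref{conj-Schoen} holds for all rationally essential manifolds and all closed aspherical manifolds.
\end{cor}

A single doubling is not enough here, since the double of the complement of a neighborhood of $S$ can be inessential. We divide $S$ into small pieces, cut them off at widely different scales, and double after each cut. The result is essential by the reflection group trick of Davis \cite{Davis}. Reflections were used in scalar curvature geometry by Gromov \cite{Gro14a}.

\begin{rmrk}
We use the preprint \cite{OAI} only through \eqref{eqn-closed}, in the last step of the two non-existence proofs. Theorem \ref{thm-double} and Propositions \ref{prop-essential} and \ref{prop-RCD} do not depend on it. Neither does Theorem \ref{thm-main} when $W$ is a torus or is enlargeable, as \cite{SY22,CS} then suffice. We do not know whether the exponent is sharp in Theorem \ref{thm-PI}.
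\end{rmrk}

Section \ref{sect-main} proves Theorem \ref{thm-double} and the non-existence result in Theorem \ref{thm-main}, assuming a cutting statement which is established in Section \ref{sect-analysis}. Section \ref{sect-PI} proves non-existence in the setting of Theorem \ref{thm-PI}. Section \ref{sect-rigidity} treats rigidity. Appendix \ref{sect-appendix} contains two lemmas on singular $\mu$-bubbles, needed only for $n\ge8$.

\section{Proof of the non-existence result in Theorem \ref{thm-main}}\label{sect-main}

Throughout, $(M,g)$ is a connected smooth Riemannian manifold without boundary, of dimension $n\ge3$. The set $S$ is closed in $\M$, and we give it volume zero. We write $B_r(A)$ for the open $r$-neighborhood of a set $A$. Domains and closed manifolds may be disconnected. The mean curvature $H$ of a boundary is the divergence of the outward unit normal $\nu$.

\begin{defn}\label{defn-negligible}
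The singular set is \emph{$\kappa$-negligible} if, for every compact $A\subset S$ and every $\tau>0$, there are finitely many sets $A_i\subset S$ covering $A$ and radii $r_i\in(0,\tau)$ such that
\[
\sum_i r_i^{-\kappa}\vol B_{r_i}(A_i)<\tau .
\]
\end{defn}

Condition \eqref{eqn-volume} gives such a cover, for $\kappa=3-\frac2n$, by a single set. Negligibility is unchanged if $g$ is replaced by a uniformly equivalent metric. This lets us use the following version of Kazdan's deformation \cite{Kazdan}.

\begin{lem}\label{lem-deform}
If $\Sc_g\ge0$ and $g$ is not Ricci flat, then $g$ is uniformly equivalent to a smooth metric with $\Sc>0$ everywhere.
\end{lem}

\begin{proof}
Put $c=\frac{n-2}{4(n-1)}$. After changing $g$ on a compact set, we can find a compact connected smooth domain $K$ and a smooth function $\sigma\le c\Sc_g$, supported in the interior of $K$, such that $-\Delta+\sigma$ has positive first Neumann eigenvalue on $K$. If $\Sc_g\not\equiv0$, any such $\sigma\ge0$ with $\sigma\not\equiv0$ will do. If $\Sc_g\equiv0$, take $g_t=g-t\eta\Ric_g$ and $\sigma=c\Sc_{g_t}$, where $\eta\ge0$ is supported inside $K$ and $\eta\Ric_g\not\equiv0$. The first eigenvalue vanishes at $t=0$ and has derivative $c\vol(K)^{-1}\int\eta|\Ric_g|^2>0$ there, so a small $t>0$ works.

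The first Neumann eigenvalue is then positive on every compact connected smooth domain containing $K$. Let $0\le\xi\in C_c^\infty(M)$, $\xi\not\equiv0$, and fix such a domain $K'$ with $Z=\supp\sigma\cup\supp\xi$ in its interior. On the members $N\supset K'$ of a connected exhaustion, solve $(-\Delta+\sigma)u_N=\xi$ with Neumann condition. Then $u_N>0$, and testing with $u_N$ bounds $\|u_N\|_{L^2(K')}$ independently of $N$. By the maximum principle, $\min_Zu_N\le u_N\le\max_Zu_N$. By interior estimates a subsequence converges to a solution $u_\xi\ge0$ on $M$ which satisfies the same two inequalities. It is positive by the strong maximum principle, so it lies between two positive constants.

Choose $\xi_i$ whose positivity sets cover $M$, and let $u=\sum\eps_iu_{\xi_i}$, with $\eps_i>0$ so small that the sum converges uniformly and in $C^\infty_{\rm loc}$. Then $-\Delta u+c\Sc_gu>0$, and $u^{4/(n-2)}g$ is the required metric.
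\end{proof}

We work with Perelman's weighted scalar curvature for the measure $e^fd\vol$,
\[
P_g(f)=\Sc_g-2\Delta f-|\nabla f|^2=e^{-f/2}(-4\Delta+\Sc_g)e^{f/2}.
\]

\begin{defn}
Let $O\subset U$ be open subsets of a Riemannian manifold. A continuous function $q\ge0$ \emph{shields $O$ in $U$} if there is a closed set $Z\subset U$ with the following property. For every large $R$ there is a locally Lipschitz function $h\ge0$ with
\[
h=R\ \text{ on }O,\qquad h=0\ \text{ off }Z,\qquad 2|\nabla h|\le h^2+q\ \text{ a.e.}
\]
\end{defn}

Since $h^2+q$ is continuous, the last inequality bounds the local Lipschitz constant of $h$ at every point. Hence shielding is preserved under pull-back by $1$-Lipschitz maps. The following proposition is proved in Section \ref{sect-analysis}.

\begin{prop}\label{prop-cut}
Suppose that $q_j$ shields $O_j$ in $U_j\subset M$ for $1\le j\le m$, that $M\setminus\bigcup O_j$ is compact, and that $P_g(f)>\sum q_j$ for some smooth $f$. Then there are a closed $n$-manifold $Y$ admitting a metric with $\Sc>0$, a continuous map $\pi:Y\to M$, and closed sets $Y^s$, $s\in\{+,-\}^m$, covering $Y$, such that:
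\begin{enumerate}
\item If $s_j\ne s'_j$, then $\pi(Y^s\cap Y^{s'})\subset U_j$.
\item The map $\pi$ is injective on $Y^+:=Y^{(+,\dots,+)}$, and takes its interior diffeomorphically onto an open set containing $M\setminus\bigcup U_j$. If $M$ is oriented, then so is $Y$, and this diffeomorphism preserves orientation.
\item If $m=1$, then $\pi(Y^+)$ is a compact smooth domain and $Y$ is its double.
\end{enumerate}
\end{prop}

To produce shields we change the metric conformally. For a smooth function $u\ge1$ put
\[
\omega=u^{\frac2{n-2}},\qquad \tilde g=\omega^2g .
\]
We have $\omega^2\Sc_{\tilde g}=\Sc_g-\frac{4(n-1)}{n-2}\frac{\Delta u}u$ and $\omega^2\Delta_{\tilde g}\log u=\frac{\Delta u}u+|\nabla\log u|^2$. Therefore
\begin{equation}\label{eqn-conformal}
\omega^2P_{\tilde g}(-\log u)=\Sc_g-\tfrac{2n}{n-2}\,\frac{\Delta u}{u}+|\nabla\log u|^2 .
\end{equation}
The last term pays for the shield. In the next lemma, distances and gradients refer to $g$.

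\begin{lem}\label{lem-shield}
Let $\eps>0$, $1\le a\le b$, and $\ell=\max\{a,\min\{u,b\}\}$. Let $\zeta:M\to[0,1]$ be Lipschitz, with support in an open set $U$. Suppose that finitely many sets $A_i\subset\M$ and numbers $r_i>0$, $T_i\in(0,b]$ satisfy
\[
\eps r_iT_i^{\frac n{n-2}}\ge2,\qquad\text{and}\qquad \zeta=1,\ \ u\ge T_i\ \text{ on }M\cap B_{2r_i}(A_i).
\]
Define
\[
\mathcal E=\begin{cases}4\eps\ell\omega|\nabla\zeta|&\text{where }u\le b,\\
3(\eps b\omega)^{2/3}|\nabla\zeta|^{4/3}&\text{where }u>b.\end{cases}
\]
Then every continuous $q$ with $\omega^2q\ge|\nabla\log\ell|^2+\mathcal E$ a.e.\ shields $O=M\cap\bigcup B_{r_i}(A_i)$ in $U$, with respect to $\tilde g$.
\end{lem}

\begin{proof}
In terms of $g$, the inequality to be proved is $2\omega|\nabla h|-\omega^2h^2\le\omega^2q$. First consider $h_*=\eps\zeta^2\ell$. We have
\[
2\omega|\nabla h_*|-\omega^2h_*^2\le4\eps\ell\omega\zeta|\nabla\zeta|+2\omega h_*|\nabla\log\ell|-\omega^2h_*^2 .
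\]
The last two terms add up to at most $|\nabla\log\ell|^2$, which settles the case $u\le b$. Where $u>b$, the right side is $4\beta\zeta|\nabla\zeta|-\beta^2\zeta^4$ with $\beta=\eps b\omega$, and this is at most $3\beta^{2/3}|\nabla\zeta|^{4/3}$ by Young's inequality.

Next put $h_i=\eps T_ir_i/(d(\cdot,A_i)-r_i)_+\in(0,\infty]$ on $B_{2r_i}(A_i)$, and $h_i=0$ elsewhere. Where $0<h_i<\infty$ we have $\omega\ge T_i^{2/(n-2)}$, and so
\[
2|\nabla h_i|\le\frac{2h_i^2}{\eps T_ir_i}\le\omega h_i^2 .
\]
At the boundary of $B_{2r_i}(A_i)$, the function $h_i$ tends to $\eps T_i\le h_*$. Hence $h=\min\{R,\max\{h_*,\max_ih_i\}\}$ is locally Lipschitz. It satisfies the inequality a.e., equals $R$ on $O$, and vanishes off $\supp\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-double}]
By Lemma \ref{lem-deform} we may assume $\Sc_g>0$. Let $K\subset M$ be compact. Choose a smooth $\zeta:M\to[0,1]$ which vanishes near $K$ and equals $1$ off a compact set. Choose $0\le\sigma\in C_c^\infty(M)$, $\sigma\not\equiv0$, and $\eps>0$ so that
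\begin{equation}\label{eqn-room}
\tfrac{2n}{n-2}\sigma+32\eps|\nabla\zeta|<\Sc_g .
\end{equation}
Let $K'=\supp\sigma\cup\supp(1-\zeta)$, and fix a connected open set $N$ with $K'\subset N\Subset M$. Put $r_0=2/\eps$, $T_0=1$ and $A_0=\{x\in\M:d(x,K')\ge3r_0\}$, which may be empty.

Since $\M$ is a complete, locally compact length space, its closed bounded subsets are compact. Let $\tau>0$. By negligibility we can cover $S\setminus A_0$ by finitely many sets $A_i\subset S$, $i\ge1$, and choose radii $r_i$, so that $B_{4r_i}(A_i)\cap N=\emptyset$ and
\begin{equation}\label{eqn-mass}
\sum_{i\ge1}T_ir_i^{-2}\vol B_{4r_i}(A_i)<\tau,\qquad T_i:=\Big(\frac2{\eps r_i}\Big)^{\frac{n-2}n}.
\end{equation}
This is where the exponent $2+\frac{n-2}n=3-\frac2n$ enters.

For $i\ge1$ let $D_i$ be a relatively closed smooth domain in $M$ with $M\cap B_{2r_i}(A_i)\subset D_i\subset B_{3r_i}(A_i)$. Let $e_i$ minimize $I(e)=\int_M(|\nabla e|^2+\sigma e^2)$ among all $e\in H^1_{\rm loc}(M)$ equal to $1$ on $D_i$. A minimizer with $0\le e_i\le1$ exists by truncation and weak compactness. It is continuous, and it solves $\Delta e_i=\sigma e_i$ off $D_i$. The variation $e_i+t(1-e_i)$ shows that $I(e_i)=\int\sigma e_i$. Comparison with a piecewise linear function of $d(\cdot,A_i)$ shows that $I(e_i)\le r_i^{-2}\vol B_{4r_i}(A_i)$. Thus $v=\sum_{i\ge1}T_ie_i$ is a nonnegative solution of $\Delta v=\sigma v$ on $N$, with $\int\sigma v<\tau$ by \eqref{eqn-mass}. By the Harnack inequality on the fixed set $N$, we have $v\le\frac12$ on $K'$ if $\tau$ is small.

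Let $\Phi:[0,1]\to[0,1]$ be smooth and concave, with $\Phi(t)\le2t$ and $\Phi=1$ near $1$. Then $\Phi(e_i)$ is smooth on $M$, and $\Delta\Phi(e_i)\le\sigma\Phi(e_i)$ because $t\Phi'(t)\le\Phi(t)$. So $u=1+\sum_{i\ge1}T_i\Phi(e_i)$ satisfies
\[
\Delta u\le\sigma u,\qquad u\le2\ \text{ on }K',\qquad u\ge T_i\ \text{ on }M\cap B_{2r_i}(A_i)\quad(i\ge0).
\]
Apply Lemma \ref{lem-shield} with $a=1$, $b=\max\{2,\max T_i\}$ and $U=M\setminus K$. On $K'$ we have $\ell\omega\le2^{n/(n-2)}\le8$. Hence $q=\omega^{-2}(|\nabla\log u|^2+32\eps|\nabla\zeta|)$ shields $O=M\cap\bigcup_{i\ge0}B_{r_i}(A_i)$ in $U$. The set $M\setminus O$ is closed and bounded in $\M$, so it is compact. By \eqref{eqn-conformal} and \eqref{eqn-room}, $P_{\tilde g}(-\log u)>q$. Proposition \ref{prop-cut} with $m=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of the non-existence result in Theorem \ref{thm-main}]
Suppose that $g$ is not Ricci flat. Apply Theorem \ref{thm-double} to the compact set $K=W\setminus(\text{open ball})\subset X\#W$. Take the component of the double which contains the first copy of $K$. If it is not orientable, pass to its orientation cover, to which $K$ lifts. We get a closed oriented manifold with $\Sc>0$ which contains $K$, and therefore maps onto $W$ with degree one. It is rationally essential, contrary to \eqref{eqn-closed}. If $W$ is enlargeable, then so is this manifold, and we already contradict \cite{CS}.
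\end{proof}

\begin{exam}\label{exam-sharp}
Let $D$ be a small closed round ball in a flat torus $(T^n,g_0)$, and let $M=T^n\setminus D\cong\R^n\#T^n$. Solve $-\Delta w=1$ on $M$ with $w=0$ on $\partial D$. Then $g=w^{4/(n-2)}g_0$ has $\Sc_g>0$. By the Hopf lemma, $w$ is comparable to $t=d_{g_0}(\cdot,D)$. So $S$ is a single point, $d_g(\cdot,S)$ is comparable to $t^{n/(n-2)}$, and $\vol_g\{t<t_0\}$ is comparable to $t_0^{(3n-2)/(n-2)}$. Hence $\vol B_r(S)$ is comparable to $r^{3-2/n}$. This is the familiar singularity of the Schwarzschild metric with negative mass; compare \cite[Section 8]{LM} and the remark after Theorem D in \cite{BZ}.
\end{exam}

\section{Analysis on domains bounded by $\mu$-bubbles}\label{sect-analysis}

In this section $(Y,g)$ is a closed Riemannian $n$-manifold and $p$ is a continuous function on $Y$. For a compact smooth domain $\Omega\subset Y$ and $\phi\in H^1(\Omega)$, put
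\[
Q_\Omega(\phi)=\int_\Omega\big(4|\nabla\phi|^2+(\Sc_g-p)\phi^2\big)+2\int_{\partial\Omega}H\phi^2 .
\]
Given a smooth $f$, let $d\mu$ and $da$ be the volume and area measures multiplied by $e^f$. Integration by parts gives
\begin{equation}\label{eqn-ground}
Q_\Omega(e^{f/2}\psi)=\int_\Omega\big(4|\nabla\psi|^2+V\psi^2\big)d\mu+2\int_{\partial\Omega}(H+\partial_\nu f)\psi^2da,\qquad V:=P_g(f)-p .
\end{equation}

For $k\in C^\infty(Y)$ we minimize, among all sets of finite perimeter, the functional
\[
\F_k(E)=\int_{\partial^*E}da+\int_Ek\,d\mu .
\]
We recall the standard theory; see \cite[Part III]{Maggi} and \cite{Giusti}. Minimizers exist. We take them to be closed, with $\partial E$ the support of the perimeter measure, and write $E^\circ$ for the interior. The boundary is smooth off a closed set $\sing E$ of Hausdorff dimension at most $n-8$, and $H+\partial_\nu f=-k$ on the smooth part. The following facts hold uniformly for $|k|\le\Lambda$.
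\begin{itemize}
\item[(M1)] There is $c>0$ with $\mu(E\cap B_r(x))\ge cr^n$ for all $x\in E$ and $r<c$.
\item[(M2)] Rescalings of minimizers by factors tending to infinity subconverge to perimeter minimizers in $\R^n$. Boundary points converge to boundary points, and singular points to singular points.
\item[(M3)] A boundary point is regular if a tangent cone there contains, or is contained in, a half-space.
\end{itemize}

\begin{lem}\label{lem-cut}
Suppose that $q$ shields $O$ in $U\subset Y$, that $A\subset O$ is compact, and that $P_g(f)>p+q$ on the closure of $Y\setminus A$. Then there is a compact smooth domain $\Omega\subset Y\setminus A$, containing $Y\setminus U$ in its interior, such that $Q_\Omega$ is positive definite.
\end{lem}

\begin{proof}
\emph{Step 1: barriers.} Fix $\delta>0$ with $V\ge q+3\delta$ on $Y\setminus A$, and let $Z$ be the closed set in the definition of shielding. Choose compact smooth domains $D\subset O$ and $D'\subset Y\setminus Z$ whose interiors contain $A$ and $Y\setminus U$ respectively. They are disjoint. Extend their outward normals to a smooth vector field $\mathbf n$ with $|\mathbf n|\le1$, and put
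\[
C_0=\sup|\dv\mathbf n+\langle\mathbf n,\nabla f\rangle|+2\sup|\nabla f|+1 .
\]
Take a shielding function with $R\ge C_0$ and mollify it. This gives a smooth $h\ge0$ with $h\ge C_0$ on $D$, $h=0$ near $D'$, and
\begin{equation}\label{eqn-h}
V+h^2-2|\nabla h|\ge2\delta\quad\text{on }Y\setminus A .
\end{equation}
Let $k_0=h-C_0\chi$, where $0\le\chi\le1$ is smooth, equals $1$ on $D'$, and is supported in $\{h=0\}$. Note that $hk_0=h^2$.

Let $E$ minimize $\F_k$, where $-C_0\le k\le k_0$. By the divergence theorem for $\mathbf n$, removing $D$ from $E$ increases the weighted perimeter by at most $(C_0-1)\mu(E\cap D)$. Likewise, adding $D'$ increases it by at most $(C_0-1)\mu(D'\setminus E)$. Since $k_0\ge C_0$ on $D$ and $k=-C_0$ on $D'$, minimality gives
\begin{equation}\label{eqn-confine}
\mu(E\cap D)\le\int_Y(k_0-k)\,d\mu,\qquad D'\subset E .
\end{equation}

\emph{Step 2: a bubble which is mean convex near its singular set.} Suppose that $k'\le k$, and that $E$ and $E'$ minimize $\F_k$ and $\F_{k'}$. Submodularity of the perimeter gives
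\[
\F_{k'}(E\cup E')+\F_k(E\cap E')\le\F_{k'}(E')+\F_k(E),
\]
so $E\cup E'$ also minimizes $\F_{k'}$.

Fix a small $s>0$ and let $E_0$ minimize $\F_{k_0}$. Given $k_i$, $E_i$ and points $x_0,\dots,x_{i-1}$, stop if $\sing E_i\subset\bigcup_{l<i}B_s(x_l)$. Otherwise pick $x_i\in\sing E_i$ outside this union. Take a cut-off function $\chi_i$ which equals $1$ on $B_s(x_i)$ and is supported in $B_{2s}(x_i)$. Put $k_{i+1}=(1-\chi_i)k_i-C_0\chi_i\le k_i$, and let $E_{i+1}\supset E_i$ minimize $\F_{k_{i+1}}$. The points $x_i$ are $s$-separated, so the process stops.

Call the final data $k$ and $E$. Then $k=-C_0$ on a neighborhood $N$ of $\sing E$, and $k=k_0$ off $N_s=\bigcup B_{2s}(x_i)$. The sets $E_i$ are nested, so Lemma \ref{lem-porous} shows that $\mu(N_s)\to0$ as $s\to0$. By \eqref{eqn-confine} and (M1), $E\cap A=\emptyset$ for small $s$. The constants below do not depend on $s$.

\emph{Step 3: the trace inequality.} Let $w\ge0$ be smooth on $Y$. Comparing $E$ with $E\setminus\{w>t\}$ gives, for almost every $t>0$,
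\[
\int_{\partial E\cap\{w>t\}}da+\int_{E\cap\{w>t\}}k\,d\mu\le\int_{E\cap\{w=t\}}da .
\]
We integrate in $t$ and use the coarea formula:
\begin{equation}\label{eqn-trace}
\int_{\partial E}w\,da\le\int_E(|\nabla w|-kw)\,d\mu .
\end{equation}
Let $\psi\in C^\infty(Y)$, and write $\|\psi\|^2=\int_E(|\nabla\psi|^2+\psi^2)d\mu$. By \eqref{eqn-trace} with $w=\psi^2$, the $BV$ norm of $\psi^21_E$ on $Y$ is at most $C\|\psi\|^2$. The Sobolev and H\"older inequalities on $Y$ then give
\begin{equation}\label{eqn-small}
\int_{E\cap N_s}\psi^2d\mu\le C\mu(N_s)^{1/n}\|\psi\|^2 .
\end{equation}
Since $h$ is bounded, there is $\theta\in(0,\delta)$ such that $4h|\psi||\nabla\psi|\le(4-\theta)|\nabla\psi|^2+(h^2+\delta)\psi^2$. Now \eqref{eqn-trace} with $w=h\psi^2$ gives
\[
2\int_{\partial E}h\psi^2da\le\int_E\Big((4-\theta)|\nabla\psi|^2+\big(2|\nabla h|+h^2-2hk+\delta\big)\psi^2\Big)d\mu .
\]
We have $hk=h^2$ off $N_s$, and $k_+\le h$ everywhere. So by \eqref{eqn-h} and \eqref{eqn-small} we can fix $s$ so small that
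\begin{equation}\label{eqn-coercive}
\int_E\big(4|\nabla\psi|^2+V\psi^2\big)d\mu-2\int_{\partial E}k_+\psi^2da\ge\frac\theta2\|\psi\|^2 .
\end{equation}
This extends to all $\psi\in H^1(E^\circ)$. Indeed, $k_+$ vanishes near $\sing E$, so both sides are continuous on $H^1(E^\circ)$. Smooth functions are dense in that space: truncate, cut off near $\sing E$, which has zero capacity, and extend across the smooth boundary.

\emph{Step 4: smoothing.} At regular points of $\partial E$ in $N$ we have $H\ge\sup|\nabla f|+1$. Lemma \ref{lem-smooth} gives smooth domains $\Omega_i$ exhausting $E^\circ$, such that $H+\partial_\nu f\ge0$ on $\partial\Omega_i$ in a fixed neighborhood of $\sing E$, and $\partial\Omega_i\to\partial E$ in $C^2$ away from $\sing E$. We claim that $\Omega=\Omega_i$ works for large $i$.

If not, then by \eqref{eqn-ground} and $V\ge3\delta$ there are, along a subsequence, functions $\psi_i$ with
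\[
\int_{\Omega_i}\big(4|\nabla\psi_i|^2+V\psi_i^2\big)d\mu=1\le2\int_{\partial\Omega_i}(H+\partial_\nu f)_-\,\psi_i^2\,da .
\]
They are bounded in $H^1(\Omega_i)$, so they subconverge weakly in $H^1_{\rm loc}(E^\circ)$ to some $\psi\in H^1(E^\circ)$. The boundary integrands vanish near $\sing E$. Elsewhere the boundaries converge in $C^2$, and the traces converge in $L^2$ by compactness of the trace map. Therefore
\[
\int_E\big(4|\nabla\psi|^2+V\psi^2\big)d\mu\le1\le2\int_{\partial E}k_+\psi^2da .
\]
In particular $\psi\ne0$, and this contradicts \eqref{eqn-coercive}.
\end{proof}

The next lemma is a version, for quadratic forms, of the doubling construction of \cite{GL80} and the corner smoothing of Miao \cite{Miao}.

\begin{lem}\label{lem-double}
Suppose that $Q_\Omega$ is positive definite. Then the double $D\Omega$ carries a smooth metric $g'$ and a smooth function $f'$ such that the folding map $\pi:D\Omega\to\Omega\subset Y$ is $1$-Lipschitz and $P_{g'}(f')>p\circ\pi$.
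\end{lem}

\begin{proof}
By the Rellich and trace theorems, $Q_\Omega$ is coercive on $H^1(\Omega)$. Near $\partial\Omega$ write $g=dt^2+g_t$, where $t\ge0$ is the distance to $\partial\Omega$. Then $\tr_{g_0}\dot g_0=-2H$, and the doubled metric is $dt^2+g_{|t|}$. Let $\tau_1$ be smooth, even and convex, with $\tau_1(t)=|t|$ for $|t|\ge1$, and put $\tau(t)=\eps\tau_1(t/\eps)$. The smooth metrics $g^\eps=dt^2+g_{\tau(t)}$ converge uniformly to the doubled metric as $\eps\to0$. On $\{|t|\le\eps\}$ we have $\Sc_{g^\eps}=2\tau''H+O(1)$.

The measure $\tau''dt$ is nonnegative, has mass $2$, and is supported in $[-\eps,\eps]$. For $\phi\in H^1(D\Omega)$, the traces on $\{t=t_0\}$ and $\{t=0\}$ differ by at most $C|t_0|^{1/2}\|\phi\|_{H^1}$ in $L^2$. Hence the quadratic form of $-4\Delta_{g^\eps}+\Sc_{g^\eps}-p\circ\pi$ differs from the sum of the forms $Q_\Omega$ of the two halves by $o(1)\|\phi\|_{H^1}^2$. So it is coercive for small $\eps$. It remains so if we multiply $g^\eps$ by a constant $1+O(\eps)$, chosen to make $\pi$ $1$-Lipschitz, and replace $p\circ\pi$ by a slightly larger smooth function. On each component let $e^{f'/2}$ be a positive first eigenfunction of the resulting operator.
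\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-cut}]
Take a compact smooth domain in $M$ whose interior contains $M\setminus\bigcup O_j$. Let $Y_0$ be its double, with folding map $\pi_0:Y_0\to M$. Let $\mathcal C$ be a closed collar of the seam with $\pi_0(\mathcal C)\subset\bigcup O_j$. Choose a smooth metric $g_0$ and a smooth function $f_0$ on $Y_0$ which agree with the pull-backs of $g$ and $f$ off $\mathcal C$, and for which $\pi_0$ is $1$-Lipschitz. Choose $0\le\beta_j\in C_c(O_j)$ whose sum is positive and large on $\pi_0(\mathcal C)$. Then
\begin{equation}\label{eqn-induction}
P_{g_j}(f_j)>\sum_{i>j}(q_i-\beta_i)\circ\pi_j\quad\text{on }Y_j
\end{equation}
holds for $j=0$.

Suppose that \eqref{eqn-induction} holds for $j-1$, with $\pi_{j-1}$ $1$-Lipschitz. Apply Lemma \ref{lem-cut} on $Y_{j-1}$, taking for $q$, $p$, $A$, $O$, $U$ the pull-backs of $q_j$, $\sum_{i>j}(q_i-\beta_i)$, $\supp\beta_j$, $O_j$, $U_j$. We obtain a domain $\Omega_j$. Let $Y_j=D\Omega_j$, and let $\pi_j$ be the folding map followed by $\pi_{j-1}$. Lemma \ref{lem-double} gives \eqref{eqn-induction} for $j$. At the end $P_{g_m}(f_m)>0$, and $e^{2f_m/(n-1)}g_m$ has scalar curvature
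\[
e^{-2f_m/(n-1)}\big(P_{g_m}(f_m)+\tfrac1{n-1}|\nabla f_m|^2\big)>0 .
\]

Label the halves of each double by $+$ and $-$. In the oriented case, orient each double by its $+$ half. The image of $Y_m$ in $Y_0$ misses the seam, because $\pi_m(Y_m)$ misses every $\supp\beta_j$. Let $Y$ be the union of the components of $Y_m$ lying over the $+$ half of $Y_0$, and let $\pi=\pi_m|_Y$. Let $Y^s$ consist of the points whose image in $Y_j$ lies in the closed half $s_j$, for each $j\ge1$. The seam $\partial\Omega_j$ lies over $U_j$, which gives (1). Each folding map identifies the $+$ half of $Y_j$ with $\Omega_j$, whose interior contains $\pi_{j-1}^{-1}(M\setminus U_j)$. This gives (2) and (3).
\end{proof}

\section{Proof of the non-existence result in Theorem \ref{thm-PI}}\label{sect-PI}

In this section $M$ is oriented, $\M$ is compact, and $\mathcal H^{n-3+2/n}(S)=0$. Ahlfors regularity and the Poincar\'e inequality mean that
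\[
C^{-1}r^n\le\vol B_r(x)\le Cr^n,\qquad \inf_{t\in\R}\int_{B_r(x)}|\phi-t|^2\le Cr^2\int_{B_{Cr}(x)}|\nabla\phi|^2
\]
for all $x\in\M$, $r\le\operatorname{diam}\M$ and Lipschitz $\phi$. Covering $S$ by balls shows that it is $(3-\frac2n)$-negligible.

\begin{defn}\label{defn-essential}
The space $\M$ is \emph{rationally essential} if there are a connected aspherical simplicial complex $B$, a nonempty finite subcomplex $L$ of dimension at most $n-2$, and a continuous map $c:\M\to B$ taking a neighborhood of $S$ into $L$, such that
\[
c_*[M]\ne0\quad\text{in }H_n(B,L;\Q)\cong H_n(B;\Q).
\]
Here $[M]\in H_n(M,M\setminus K;\Q)$ is the fundamental class, for a large compact $K\subset M$.
\end{defn}

The condition near $S$ can always be arranged by a homotopy. Make $c$ Lipschitz, so that $\mathcal H^{n-1}(c(S))=0$; push $c(S)$ into the $(n-2)$-skeleton by radial projections; then retract a neighborhood of that skeleton. So for a closed manifold $\M$ this is the usual notion.

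By \eqref{eqn-closed}, the next proposition shows that the metric in Theorem \ref{thm-PI} is Ricci flat.

\begin{prop}\label{prop-essential}
Under the hypotheses of Theorem \ref{thm-PI}, suppose that $g$ is not Ricci flat. Then some rationally essential closed smooth $n$-manifold admits a metric with $\Sc>0$.
\end{prop}

We first show that the pieces of $S$ can be shielded simultaneously.

\begin{lem}\label{lem-many}
Suppose $\Sc_g>0$, and let $U_1,\dots,U_m$ be open subsets of $\M$ covering $S$. Then there is a smooth $u\ge1$ such that $\tilde g=u^{4/(n-2)}g$, $f=-\log u$ and the sets $U_j\cap M$ satisfy the hypotheses of Proposition \ref{prop-cut}, for suitable $O_j$ and $q_j$.
\end{lem}

\begin{proof}
\emph{Step 1: the Green's function.} Fix $0\le\sigma\in C_c^\infty(M)$, $\sigma\not\equiv0$, with $\frac{2n}{n-2}\sigma<\Sc_g$. By Sturm \cite{Sturm}, volume doubling and the Poincar\'e inequality give two-sided Gaussian bounds for the heat kernel $p_t$ of $\M$. The heat kernel of $-\Delta+\sigma$ lies between $e^{-t\sup\sigma}p_t$ and $p_t$. It decays exponentially as $t\to\infty$, since the first eigenvalue is positive. Integrating in $t$, we find that the Green's function $G$ of $-\Delta+\sigma$ satisfies
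\[
C_*^{-1}d(x,y)^{2-n}\le G(x,y)\le C_*d(x,y)^{2-n}.
\]
We also write $G$ for the integral operator; note that $G\sigma=1$. The bounds imply $G(x,z)G(z,y)\le CG(x,y)(G(x,z)+G(z,y))$. By Ahlfors regularity, $G(x,\cdot)$ is bounded in $L^t$, uniformly in $x$, for each $t<\frac n{n-2}$. Let $\|\cdot\|$ be the norm of $L^{2n/3}$. Since $\frac{2n}3>\frac n2$, H\"older's inequality gives $\delta_0>0$ such that
\begin{equation}\label{eqn-3G}
G(V\,G\xi)\le\tfrac12G\xi\qquad\text{whenever }V,\xi\ge0\text{ and }\|V\|\le\delta_0 .
\end{equation}
Put $\vartheta=\frac4{3(n-2)}$, so that $\omega^{2/3}=u^\vartheta$. Since $\frac{2n}3\vartheta<\frac n{n-2}$, we also have
\begin{equation}\label{eqn-Lp}
\|(G\xi)^\vartheta\|\le C\Big(\int\xi\Big)^\vartheta\qquad\text{for }\xi\ge0 .
\end{equation}

\emph{Step 2: choice of scales.} Write $S=\bigcup S_j$ with $S_j\subset U_j$ compact. Choose $d_0>0$ and $\Lambda$-Lipschitz functions $\zeta_j:\M\to[0,1]$, supported in $U_j$ and equal to $1$ on $B_{2d_0}(S_j)$. Fix a constant $\delta_1>0$ with $\|m\delta_1\|\le\delta_0/2$. We choose numbers $a_j,\eps_j,b_j,C_j$ and a bounded smooth function $v_j\ge0$ on $M$, by induction on $j$. Set $b_0=1$. First take
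\[
a_j>\max\Big\{b_{j-1},\ 2\Big(3+\sum_{i<j}\sup v_i\Big)\Big\},\qquad 4\Lambda\eps_ja_j^{\frac n{n-2}}=\delta_1 .
\]
Cover $S_j$ by finitely many balls $B_r(x)$ with $x\in S_j$ and $r<d_0$, and let $O_j$ be the intersection of their union with $M$. To each ball assign $T=(2/(\eps_jr))^{(n-2)/n}$, and a nonnegative function in $C_c^\infty(M\cap B_r(x))$ with integral $C_*(3r)^{n-2}T$. Let $\xi_j$ be the sum of these functions and put $v_j=G\xi_j$. Then $v_j\ge T$ on $B_{2r}(x)$ for each ball. Moreover
\[
\int\xi_j=C(\eps_j)\sum r^{n-3+2/n},
\]
which we can make as small as we like. By \eqref{eqn-Lp} we can therefore arrange that
\[
v_j\le1\ \text{ off }B_{2d_0}(S_j),\qquad \sum_{i<j}C_i\|v_j^\vartheta\|\le\frac{\delta_0}{2m}.
\]
Let $b_j$ be the maximum of $a_j$ and the numbers $T$.

To define $C_j$, let $\mathcal E_j$ be the function $\mathcal E$ of Lemma \ref{lem-shield} for the data $\eps_j,a_j,b_j,\zeta_j$. We claim that there is a constant $C_j$, independent of the functions $v_i$ with $i>j$, such that
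\begin{equation}\label{eqn-error}
1\le u\le2\Big(1+\sum_{i=1}^mv_i\Big)\quad\Longrightarrow\quad \mathcal E_j\le V_j:=\delta_1+C_j\sum_{i>j}v_i^\vartheta .
\end{equation}
Where $\nabla\zeta_j\ne0$ we have $v_j\le1$, and so $u\le a_j\max\{1,t\}$ with $t=\sum_{i>j}v_i$. If $t\le1$, then $\mathcal E_j\le4\Lambda\eps_ja_j^{n/(n-2)}=\delta_1$. If $t>1$, we use the bound $\mathcal E_j\le C(\eps_j,b_j,\Lambda)u^\vartheta$, which holds for all $u\ge1$, together with $u\le a_jt$. This proves \eqref{eqn-error} and completes the induction step.

\emph{Step 3: the conformal factor.} Each $v_i$ is positive or identically zero, so $V=\sum V_j$ is smooth and bounded on $M$. By construction $\|V\|\le\delta_0$. Let $v=1+\sum v_j=G(\sigma+\sum\xi_j)$. By \eqref{eqn-3G}, iteration gives a solution of $u=v+G(Vu)$ with $v\le u\le2v$. It is smooth on $M$ and satisfies $-\Delta u+\sigma u\ge Vu$. So \eqref{eqn-conformal} gives
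\[
\omega^2P_{\tilde g}(-\log u)>V+|\nabla\log u|^2 .
\]
The intervals $[a_j,b_j]$ are disjoint. Choose continuous functions $\theta_j\ge0$ on $\R$ with $\theta_j=1$ on $[a_j,b_j]$ and $\sum\theta_j\le1$, and put
\[
q_j=\omega^{-2}\big(\theta_j(u)|\nabla\log u|^2+V_j\big).
\]
Then $P_{\tilde g}(-\log u)>\sum q_j$. By Lemma \ref{lem-shield} and \eqref{eqn-error}, $q_j$ shields $O_j$ in $U_j\cap M$. Finally, $M\setminus\bigcup O_j$ is compact because the balls cover $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-essential}]
By Lemma \ref{lem-deform} we may assume $\Sc_g>0$. Let $B,L,c$ be as in Definition \ref{defn-essential}. After a barycentric subdivision, $L$ is a flag complex. Number its vertices $1,\dots,m$, and let $L_j$ be the closed star of the vertex $j$ in the barycentric subdivision of $L$. Define
\[
\mathcal U=(\{+,-\}^m\times B)/\!\sim\,,
\]
where $(s,x)\sim(s',x)$ if $x\in L_j$ for every $j$ with $s_j\ne s_j'$.

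By Davis' theorem \cite{Davis}, \cite[Section 11.1]{DavisBook}, $\mathcal U$ is aspherical. We recall the reason. The same construction with the right-angled Coxeter group of $L$ gives a covering space of $\mathcal U$. Order the copies of $B$ in that space by word length. Each copy after the first meets the earlier ones in $\bigcup_{j\in J}L_j$ for some simplex $J$ of $L$, and this union is contractible. So the covering space is homotopy equivalent to a wedge of copies of $B$.

Every finite complex has a self-map, homotopic to the identity through maps preserving all subcomplexes, which takes a neighborhood of each subcomplex into that subcomplex: replace the barycentric coordinates $t_v$ by $(t_v-\eps)_+$ and normalize. Composing $c$ with such a map, we may assume that $S$ is covered by open sets $U_j$ with $c(U_j)\subset L_j$. Lemma \ref{lem-many} and Proposition \ref{prop-cut} now give a closed oriented manifold $Y$ with $\Sc>0$ and a map $\pi:Y\to M$. By property (1), the formula
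\[
\Phi(y)=[s,c(\pi(y))]\qquad(y\in Y^s)
\]
defines a continuous map $\Phi:Y\to\mathcal U$.

Let $\varrho:\mathcal U\to B/L$ be the quotient map on the copy of $B$ labeled $(+,\dots,+)$, and the constant map to the base point on the other copies. Then $\varrho\circ\Phi$ is induced by $c\circ\pi$ on $Y^+$, and it is constant off the part of $Y^+$ which lies over the compact set $M\setminus\bigcup U_j$. By property (2) and excision,
\[
\varrho_*\Phi_*[Y]=c_*[M]\ne0\quad\text{in }H_n(B,L;\Q).
\]
So some component of $Y$ represents a nonzero rational class in the aspherical space $\mathcal U$. That component is rationally essential.
\end{proof}

\section{Rigidity of Ricci flat metrics with negligible singular set}\label{sect-rigidity}

We use two results on a compact length space with a finite measure of full support. The first is due to Erbar--Kuwada--Sturm \cite{EKS}. Suppose that the Cheeger energy is quadratic, and that Sobolev functions with $|\nabla v|\le1$ have $1$-Lipschitz representatives. Then the space is ${\rm RCD}^*(0,n)$ provided that
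\begin{equation}\label{eqn-BE}
\frac12\int|\nabla v|^2\Delta\varphi\ge\int\varphi\Big(\frac1n(\Delta v)^2+\langle\nabla v,\nabla\Delta v\rangle\Big)
\end{equation}
for all $v,\varphi$ in the domain of $\Delta$ with $\Delta v\in H^1$, $\varphi\ge0$ and $\varphi,\Delta\varphi\in L^\infty$.

The second is \cite[Theorem 1.3]{MW}. A compact ${\rm RCD}^*(0,n)$ space has a universal cover, which splits isometrically as the product of $\R^l$ and a compact space. Here $l\le n$, and the compact factor is a point if $l=n$. The deck group, modulo a finite normal subgroup, contains $\mathbb Z^l$ with finite index.

\begin{prop}\label{prop-RCD}
Suppose that $\M$ is compact, that $S$ is $\kappa$-negligible for some $\kappa>2$, and that $\Ric_g\ge0$ on $M$. Then $(\M,d,\vol)$ is an ${\rm RCD}^*(0,n)$ space.
\end{prop}

\begin{proof}
\emph{Step 1: cut-off functions.} Definition \ref{defn-negligible} with $A=S$ shows that $\vol M<\infty$. It also shows that the functions $\eta=\min_i\min\{1,(2d(\cdot,A_i)/r_i-1)_+\}$ have compact support in $M$, and that $\eta\to1$ pointwise and $\|\nabla\eta\|_{L^\kappa}\to0$ as $\tau\to0$. In particular $\|\nabla\eta\|_{L^2}\to0$, so $C_c^\infty(M)$ is dense in $H^1(M)$. Hence the Sobolev space of $\M$ is $H^1(M)$, with the usual Dirichlet energy. A function with $|\nabla v|\le1$ is $1$-Lipschitz because $d$ is the length metric of $M$. It remains to prove \eqref{eqn-BE}.

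\emph{Step 2: if $w\in C_c^\infty(M)$ and $|\nabla w|\le1$, then $|\nabla(1-\Delta)^{-1}w|\le1$.} Let $p\in(1,2)$ have conjugate exponent $p'=4\kappa/(\kappa-2)$. Choose a smooth function $b$ on $[0,\infty)$ with $b'>0$, $b(t)=t$ for $t\le1$, and $b(t)=2t^{p-1}$ for $t\ge2$. Put $\Psi(t)=\int_0^tb$, and let $v$ minimize
\[
\int_M\Big(\Psi(|\nabla v|)+\tfrac12(v-w)^2\Big)
\]
on $W^{1,p}(M)\cap L^2(M)$. By truncation, $v$ is bounded. It solves $\dv F=v-w$, where
\[
F=\mathbf a(\nabla v)\in L^{p'}(M),\qquad \mathbf a(\xi)=b(|\xi|)\,\xi/|\xi| .
\]
The map $\mathbf a$ is smooth, and $D\mathbf a(\xi)$ is symmetric. Its eigenvalues are $b'(|\xi|)$ in the direction of $\xi$ and $b(|\xi|)/|\xi|$ in the orthogonal directions. Both are comparable to $(1+|\xi|)^{p-2}$. Bounded weak solutions of such equations are locally $C^{1,\alpha}$ \cite{Tolksdorf}, so $v$ is smooth on $M$ by Schauder theory.

Put $\mathcal B=D\mathbf a(\nabla v)$ and $z=\frac12|F|^2$. Then $\nabla F=\mathcal B\,\nabla^2v$ and $\nabla z=b'(|\nabla v|)\,\nabla^2v(F)$. Hence
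\[
\tr(\nabla F\circ\nabla F)=|\mathcal B^{1/2}\,\nabla^2v\,\mathcal B^{1/2}|^2\ge0,\qquad \nabla_FF=\mathcal A\nabla z,
\]
where $\mathcal A=\mathcal B/b'(|\nabla v|)$ is symmetric, positive and bounded. The identity $\dv(\nabla_FF)=F(\dv F)+\tr(\nabla F\circ\nabla F)+\Ric(F,F)$ now gives
\[
\dv(\mathcal A\nabla z)\ge\langle F,\nabla v-\nabla w\rangle\ge|F|(|\nabla v|-1).
\]
Let $y=(z-\frac12)_+$, which is positive exactly where $|\nabla v|>1$. Multiply by $\eta^2y$, integrate by parts, and complete the square. Since $\frac4{p'}+\frac2\kappa=1$, we get
\[
\int\eta^2y|F|(|\nabla v|-1)\le\int y^2\langle\mathcal A\nabla\eta,\nabla\eta\rangle\le C\|F\|_{L^{p'}}^4\|\nabla\eta\|_{L^\kappa}^2\longrightarrow0 .
\]
Thus $|\nabla v|\le1$. But then $F=\nabla v$ and $v\in H^1(M)$, so $v=(1-\Delta)^{-1}w$.

\emph{Step 3: the Bochner inequality.} Let $v=(1-\Delta)^{-1}w$ with $w\in C_c^\infty(M)$. By Step 2, $\nabla v$ and $\nabla\Delta v$ are bounded. On $M$ we have
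\[
\tfrac12\Delta|\nabla v|^2\ge|\nabla^2v|^2+\langle\nabla v,\nabla\Delta v\rangle .
\]
Testing with $\eta^2$ shows that $\nabla^2v\in L^2$, so $|\nabla v|^2\in H^1(M)$. Testing with $\eta\varphi$ and letting $\tau\to0$ then gives \eqref{eqn-BE}. For a general $v$ with $\Delta v\in H^1$, approximate $v-\Delta v$ in $H^1$ by $w_i\in C_c^\infty(M)$, and put $v_i=(1-\Delta)^{-1}w_i$. Then $v_i\to v$ and $\Delta v_i\to\Delta v$ in $H^1$, so \eqref{eqn-BE} passes to the limit.
\end{proof}

\begin{proof}[Proof of the rigidity results in Theorems \ref{thm-main} and \ref{thm-PI}]
By Sections \ref{sect-main} and \ref{sect-PI}, $g$ is Ricci flat. Since $3-\frac2n>2$, Proposition \ref{prop-RCD} shows that $\M$ is ${\rm RCD}^*(0,n)$.

In both cases $\M$ has a connected regular covering whose deck group $\Gamma$ satisfies $H_n(\Gamma;\Q)\ne0$. In Theorem \ref{thm-main}, pull back the universal cover of $W$ by the collapsing map $\M\to W$, which is surjective on $\pi_1$. In Theorem \ref{thm-PI}, take a component of the pull-back of the universal cover of $B$, so that $\Gamma=c_*\pi_1(\M)$. The map $c$ lifts to the covering $B'=K(\Gamma,1)$ of $B$. If $L'$ is the preimage of $L$, then $c_*[M]$ comes from $H_n(B',L';\Q)\cong H_n(\Gamma;\Q)$, and so this group is nonzero.

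Now $\Gamma$ is a quotient of the deck group of the universal cover of $\M$. So, modulo a finite normal subgroup, it is virtually abelian of rank at most $l$, and its rational homology vanishes above degree $l$. Hence $l=n$, the universal cover is $\R^n$, and $\M$ is a closed flat manifold. The inclusion of $M$ in it preserves distances, so it is a smooth isometric embedding by the Myers--Steenrod theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Schoen}]
Since $\mathcal H^{n-1}(S)=0$, almost every line with a given direction in a chart misses $S$. So $M=W\setminus S$ is connected, and $\M$ is $W$ with a distance and a measure comparable to those of a smooth metric. Theorem \ref{thm-PI} therefore applies. A submanifold of codimension at least three has zero $\mathcal H^{n-3+2/n}$-measure. For a nonorientable aspherical manifold, apply the result to the orientation cover, whose deck transformation is an isometry.
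\end{proof}

\appendix

\section{Singular points of $\mu$-bubbles}\label{sect-appendix}

We keep the notation of Section \ref{sect-analysis}, with $(Y,g)$ and $f$ fixed. Finer estimates for the union of the singular sets of a family of minimizers appear in work on generic regularity \cite{CMS}. A soft estimate is enough for us.

\begin{lem}\label{lem-porous}
For each $\Lambda$ there are $C,\alpha>0$ with the following property. If $E_0\subset\dots\subset E_l$ minimize functionals $\F_{k_i}$ with $|k_i|\le\Lambda$, then $\Sigma=\bigcup\sing E_i$ satisfies $\mu(B_s(\Sigma))\le Cs^\alpha$ for all $s>0$.
\end{lem}

\begin{proof}
We claim that there is $\theta>0$, independent of the family, such that every ball $B_r(x)$ with $x\in\Sigma$ and $r<\theta$ contains a ball of radius $\theta r$ which misses $\Sigma$. The lemma follows from this by the usual counting of cubes in charts. Indeed, for a fixed large integer $N$, at least one of the $N^n$ equal subcubes of each small cube misses $\Sigma$, and one iterates.

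If the claim fails, there are families with sets $\Sigma_j$, members $E^j$, points $x_j\in\sing E^j$ and radii $r_j\to0$, such that $\Sigma_j$ meets every ball of radius $r_j/j$ in $B_{r_j}(x_j)$. Rescale by $r_j^{-1}$ about $x_j$. By (M2), the sets $E^j$ subconverge to a minimizer $E^\infty\subset\R^n$ with $0\in\partial E^\infty$. Choose a regular point $y\in\partial E^\infty$ with $|y|<\frac12$. There are members $F^j$ of the families with singular points converging to $y$. They subconverge to a minimizer $F^\infty$ which is singular at $y$. But $F^\infty$ contains or is contained in $E^\infty$, whose tangent cone at $y$ is a half-space. This contradicts (M3).
\end{proof}

The next lemma is a local form of Gromov's smoothing of mean convex sets by inner equidistant hypersurfaces \cite{Gro14b}.

\begin{lem}\label{lem-smooth}
Let $E$ minimize $\F_k$, and let $N'\Subset N$ be open neighborhoods of $\sing E$. Suppose that $H\ge H_0+1$ at the regular points of $\partial E$ in $N$, where $H_0\ge0$ is a constant. Then $E^\circ$ is exhausted by compact smooth domains $\Omega_i$ such that $H\ge H_0$ on $\partial\Omega_i\cap N'$, and $\partial\Omega_i\to\partial E$ locally in $C^2$ away from $\sing E$.
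\end{lem}

\begin{proof}
On $E^\circ$ put $\rho=d(\cdot,\partial E)$, $\psi=\rho^{-2n}$ and $\lambda=2n\rho^{-2n-1}$. Let $x\in E^\circ$ be close to $\overline{N'}$, with $\rho(x)$ small. A nearest point $y\in\partial E$ lies in $N$, and it is regular by (M3). Bend a small piece of $\partial E$ slightly outward, quadratically about $y$, to get a hypersurface $\Gamma$ disjoint from $E^\circ$. Then $d(x,\cdot)|_\Gamma$ has a nondegenerate minimum at $y$. So $\rho_\Gamma=d(\cdot,\Gamma)$ is smooth near $x$, and
\[
\rho\le\rho_\Gamma\le d(\cdot,y),\quad\text{with equality at }x .
\]
By the second inequality, the $n-1$ tangential eigenvalues of $-\nabla^2\rho_\Gamma(x)$ are at least $-2/\rho$. By the Riccati equation, their sum is at least $H_\Gamma(y)-C\rho\ge H_0+\frac12$. The function $\rho_\Gamma^{-2n}$ touches $\psi$ from below at $x$, and its Hessian there is
\[
\lambda\Big(-\nabla^2\rho_\Gamma+\frac{2n+1}\rho\,d\rho_\Gamma\otimes d\rho_\Gamma\Big).
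\]
The normal eigenvalue of the bracket, added to any $n-2$ tangential ones, gives at least $5/\rho$. Hence the trace of this Hessian on every hyperplane is at least $(H_0+\frac12)\lambda$.

Fix a small $t>0$. On the shell $\{t/2\le\rho\le2t\}$, let $\psi_\eps$ be the Riemannian convolution of $\psi$ \cite{GW}. It is smooth, and locally it is an average of the functions $\psi\circ\Phi_v$, $|v|\le\eps$, where $\Phi_v(x)=\exp_x(\sum v^ie_i(x))$ for an orthonormal frame $(e_i)$. The maps $\Phi_v$ tend to the identity in $C^2$ as $\eps\to0$. So $\psi_\eps\to\psi$ uniformly, and $|\nabla\psi_\eps|\le\lambda+o(1)$.

Near the shell, the touching functions have bounded gradients and Hessians $\mathcal Q\ge-C_tg$. Since the form $\mathcal Q+C_tg$ is nonnegative and $d\Phi_v$ is almost isometric, composition with $\Phi_v$ preserves both lower bounds up to a uniform $o(1)$. In particular the functions $\psi\circ\Phi_v$ are uniformly semiconvex near $\overline{N'}$. We may therefore apply Fatou's lemma to their second difference quotients along $n-1$ orthogonal geodesics. It shows that, on the part of the shell in $N'$, the trace of $\nabla^2\psi_\eps$ on every hyperplane is at least $(H_0+\frac12)\lambda-o(1)$.

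Let $c$ be a regular value of $\psi_\eps$ close to $t^{-2n}$, and put
\[
\Omega=\{\rho\ge2t\}\cup\{t/2\le\rho\le2t,\ \psi_\eps\le c\}.
\]
For small $\eps$ this is a smooth domain. The mean curvature of its boundary is the tangential trace of $\nabla^2\psi_\eps$ divided by $|\nabla\psi_\eps|$, so it is at least $H_0$ in $N'$. Near the regular part of $\partial E$ the function $\rho$ is smooth, and there $\psi_\eps\to\psi$ in $C^2$. We obtain the domains $\Omega_i$ by letting $t\to0$, with $\eps$ and $|c-t^{-2n}|$ small enough for each $t$.
\end{proof}

\end{document}
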